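# Absolute continuity of stationary distributions of generalized Ornstein–Uhlenbeck processes with two jump sizes

Claude

*Autonomous unpublished manuscript*

**Abstract.** The law $\mu$ of $\int_0^{\infty}c^{-N_{t-}}\,dY_t$ is considered, where $c>1$, $\{N_t\}$ is a Poisson process, and $\{Y_t\}$ is an independent compound Poisson process with jumps $1$ and $\tau$. For $\tau=\sqrt[3]2$ it is shown that $\mu$ is continuous-singular at every jump intensity if and only if $c$ is a Pisot–Vijayaraghavan number with $\tau\in\mathbb Q(c)$. For every other real $c>1$, the law has a bounded continuous density once the intensity is large. At any fixed intensity it has such a density for all $c$ close enough to $1$. Likewise, the self-similar measure of the maps $\lambda x$, $\lambda x+1$, $\lambda x+\sqrt[3]2$ has a continuous density for every $\lambda<1$ close enough to $1$. No value of $\lambda$ is excluded and Lehmer's conjecture is not assumed. Corresponding results are proved for a class of algebraic numbers $\tau$.

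*Key words:* decomposable distribution, generalized Ornstein–Uhlenbeck process, Mahler measure, Pisot–Vijayaraghavan number, self-similar measure.

## 1. Introduction

Let $c>1$, let $\{N_t\}$ be a Poisson process, and let $\{Y_t\}$ be an independent Lévy process with a finite logarithmic moment. The generalized Ornstein–Uhlenbeck process
$$V_t=c^{-N_t}\Big(V_0+\int_0^t c^{N_{s-}}\,dY_s\Big)$$
has the stationary distribution
$$\mu=\mathcal L\Big(\int_0^\infty c^{-N_{s-}}\,dY_s\Big)=\mathcal L\Big(\sum_{j=0}^\infty c^{-j}U_j\Big).\tag{1.1}$$
Here the $U_j$ are the increments of $\{Y_t\}$ between successive jumps of $\{N_t\}$. They are independent with a common law $\rho$, so that
$$\widehat\mu(z)=\prod_{j=0}^\infty\widehat\rho(c^{-j}z).\tag{1.2}$$
A nondegenerate law of this form is either absolutely continuous or continuous-singular (Wolfe [23]). When $\rho$ has finite support, the series in (1.1) defines a homogeneous self-similar measure. When the support has two points, it is a Bernoulli convolution.

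Lindner and Sato [11] treated the case where $\{Y_t\}$ is a Poisson process. They found that $\mu$ is singular at every intensity of $\{Y_t\}$ if $c$ is a Pisot–Vijayaraghavan (P.V.) number, and absolutely continuous at high intensity for almost every $c$. This leaves two questions. For exactly which $c$ is $\mu$ singular at every intensity? And, for fixed $\rho$, is $\mu$ absolutely continuous for all $c$ near $1$? For Bernoulli convolutions the second question has been open since the work of Erdős [6, 7].

Much is known for typical $c$ and for algebraic $c$. The fair Bernoulli convolution is absolutely continuous for almost every $c\in(1,2)$ (Solomyak [20]), and the exceptions have Hausdorff dimension zero (Shmerkin [17]). Varjú [21] obtained absolute continuity, and Kittle and Kogler [9] a continuous density, for algebraic $c$ close to $1$ in terms of their arithmetic complexity. For algebraic $c\in(1,2)$ other than Salem numbers, Cheng, Fang, Ma and Zhang [4, 5] proved that absolute continuity holds exactly when the entropy rate exceeds $\log c$; see [5] for concurrent work. In [12], singularity is proved at the quartic Salem numbers in $(1,2)$, and is expressed for general $c$ by an infinite approximation condition.

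These results give no interval free of exceptions. The difficulty comes from algebraic integers whose Mahler measure is hardly larger than their modulus, and from the real numbers extremely close to them. Even full dimension of Bernoulli convolutions for all $c$ near $1$ is known only under Lehmer's conjecture (Breuillard and Varjú [2]). The dimension of homogeneous systems of three maps is studied by Rapaport and Varjú [14]. Lindenstrauss and Varjú [10] obtain absolute continuity for all ratios near $1$ in dimension at least three, but they use a spectral gap for the rotation parts, which is not available on the line.

The present paper answers both questions when $\{Y_t\}$ has two jump sizes $1$ and $\tau$, for instance with $\tau=\sqrt[3]2$. For this $\tau$ it is shown in Section 3 that $\mu$ is singular at every intensity exactly when $c$ is a P.V. number with $\tau\in\mathbb Q(c)$. For all other real $c>1$, including Salem and Liouville numbers, $\mu$ has a bounded continuous density at high intensity. It is also shown that, whenever $\rho$ has atoms at $0$, $1$ and $\tau$, the series in (1.1) has a bounded continuous density for all $c$ in an interval $(1,c_0)$. As far as we know, this had not been proved for any explicit finite set of digits on the line.

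Both results rest on a quantitative form of Pisot's theorem [13], which is the subject of Section 2. It says that the squared distances of $yc^j$ and $\tau yc^j$ from the integers, summed over $j<m$, are at least a constant times $\log m$. For a single progression and a fixed algebraic integer $c$ that is neither P.V. nor Salem, estimates of this kind are due to Bufetov and Solomyak [3].

Our proof considers a shortest counterexample. It ends with a long stretch on which the nearest integers satisfy a linear recurrence, and this recurrence turns out to be reciprocal. Running it backward produces a second geometric progression with almost the same errors, which is a shorter counterexample unless the stretch is very long. The number $\tau$ excludes very long stretches, because it forces the recurrence to have roots at a controlled distance from the unit circle.

We do not settle the case of a single jump size, and in particular not that of Bernoulli convolutions. Nor do we compute $c_0$ or the critical intensities.

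Throughout, $\|x\|$ is the distance from $x\in\mathbb R$ to $\mathbb Z$. A real algebraic integer greater than $1$ is a P.V. number if its other conjugates lie in the open unit disc. It is a Salem number if they lie in the closed disc and at least one has modulus $1$. For a polynomial $Q(z)=q_d\prod_{i=1}^d(z-\gamma_i)$ we put
$$Q^*(z)=z^dQ(1/z),\qquad M(Q)=|q_d|\prod_i\max\{1,|\gamma_i|\},$$
and we write $\|Q\|_p$ for the $\ell^p$ norm of its coefficients. Recall that $M(Q)\le\|Q\|_2$ and $\|Q\|_1\le2^dM(Q)$. The Mahler measure $M(\alpha)$ of an algebraic integer is that of its minimal polynomial. The shift on sequences is denoted by $S$.

## 2. Distance of geometric progressions from the integers

Call a number field $F\subset\mathbb R$ *admissible* if it has a nonreal embedding $s_0$ with the following property. In the orbit of the ordered pair $(s_0,\bar s_0)$ under $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$, at least one third of the pairs have the form $(s,\bar s)$. A real algebraic number $\tau$ is *admissible* if $\mathbb Q(\tau)$ contains an admissible field. The number $\sqrt[3]2$ is admissible; see Example 2.5.

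Fix an admissible $\tau$. Let $\mathbf u=(1,\tau)$, and let
$$\langle x\rangle=\big(\|x\|^2+\|\tau x\|^2\big)^{1/2}$$
be the distance from $x\mathbf u$ to $\mathbb Z^2$. Given $c>1$, put
$$\mathcal E_m(y)=\sum_{j=0}^{m-1}\langle yc^j\rangle^2 .$$

**Theorem 2.1.** *Let $I\subset(1,\infty)$ be compact, and assume one of the following:*

(i) *$I$ contains no P.V. number and no Salem number that generates $\mathbb Q(\tau)$.*

(ii) *$I=\{c\}$, where $c$ is algebraic and $\tau\notin\mathbb Q(c)$.*

*Then there is $\kappa>0$ such that*
$$\mathcal E_m(y)\ge\kappa\log(m+1)$$
*whenever $c\in I$, $1/(2c)\le|y|\le1/2$ and $m\ge1$.*

Three lemmas are needed. The first is a form of Liouville's inequality.

**Lemma 2.2.** *For every algebraic number $\theta$ there is a constant $C$ with the following property. If $f\in\mathbb Z[X]$ is nonzero, of degree at most $d$, and its coefficients are bounded in modulus by $H$, then every root $\theta'\ne\theta$ of $f$ satisfies $|\theta'-\theta|\ge(2^dH)^{-C}$.*

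*Proof.* We may assume $d\ge1$ and $|\theta'-\theta|\le1$. The numbers $f_k=f^{(k)}(\theta)/k!$ have denominators and conjugates bounded by a fixed power of $2^dH$. Taking norms, we see that each nonzero $|f_k|$ is at least a fixed negative power of $2^dH$. Since $\sum_kf_k(\theta'-\theta)^k=0$, the first nonzero $|f_k|$ is at most $|\theta'-\theta|\sum_l|f_l|$. The assertion follows. $\square$

The second lemma adapts the argument by which Salem [15] proved that the set of P.V. numbers is closed. It uses Pisot's theorem ([13]; see also Chapter I of [16]): if $c>1$ and $\sum_j\|yc^j\|^2<\infty$ for some real $y\neq0$, then $c$ is a P.V. number.

**Lemma 2.3.** *Let $Q_k\in\mathbb Z[z]$ be monic, with $Q_k(0)\ne0$ and $Q_k^*\ne\pm Q_k$. Suppose that $Q_k$ has a simple real root $\alpha_k$ such that $\alpha_k\to c>1$ and $M(Q_k)/\alpha_k\to1$. Then $c$ is a P.V. number.*

*Proof.* In this proof, norms and inner products are those of $L^2$ on the unit circle, and $H^2$ is the Hardy space. Let $\mathcal F_k$ consist of the functions $P/Q_k^*$, with $P\in\mathbb Z[z]$, that are not polynomials and have no pole on the circle. Their Taylor coefficients are integers, as $Q_k^*(0)=1$. The function $Q_k/Q_k^*$ has modulus $1$ on the circle. It belongs to $\mathcal F_k$, since otherwise it would equal $\pm1$. Choose $f_k\in\mathcal F_k$ with
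$$\|f_k\|_2^2\le\inf_{f\in\mathcal F_k}\|f\|_2^2+\tfrac12\le\tfrac32 .\tag{2.1}$$
After division by a power of $z$ we have $f_k(0)\ne0$.

Let $B_k$ be the Blaschke product with zeros $1/\gamma$, where $\gamma\ne\alpha_k$ runs with multiplicity over the roots of $Q_k$ with $|\gamma|>1$. Normalize it by $B_k(0)=\alpha_k/M(Q_k)$. Then $\|B_k-1\|_2^2=2-2B_k(0)\to0$. Put
$$b_k(z)=\frac{1-\alpha_kz}{\alpha_k-z},\qquad b(z)=\frac{1-cz}{c-z}.$$
The functions $g_k=f_kb_kB_k$ are bounded in $H^2$, so we may assume that they converge weakly to some $g$. Then $f_k\to f:=g/b$ uniformly near $0$. Hence $f$ has integer Taylor coefficients and $f(0)\ne0$.

Write $f=y/(1-cz)+h$ with $y\in\mathbb R$ and $h\in H^2$. If $y\ne0$, Pisot's theorem finishes the proof. If $y=0$, then $f$ is a nonzero integer polynomial, and
$$(f_k,f)=(g_k,fb_kB_k)\to(g,fb)=\|f\|_2^2\ge1 .$$
Thus $\|f_k-f\|_2^2\le\|f_k\|_2^2-1+o(1)$. As $f_k-f\in\mathcal F_k$, this contradicts (2.1). $\square$

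The third lemma is where admissibility matters. Its proof combines the discriminant estimate familiar from the equidistribution of numbers of small height (Bilu [1]) with the study of the first coefficient at which two expansions differ, as in Smyth [19].

**Lemma 2.4.** *Let $F$ be an admissible field and let $1<c_1<c_2$. There is a constant $C$ with the following property. Let $\alpha\in[c_1,c_2]$ be an algebraic integer of degree $d$ such that $F\subset\mathbb Q(\alpha)$ and $1/\alpha$ is conjugate to $\alpha$ over $F$. Then*
$$\log\frac{M(\alpha)}{\alpha}\ge\frac1{Cd\log^3(2d)} .$$

*Proof.* Denote the left side by $\omega$. We may assume that $\omega\le\min\{1/d,\frac12\log c_1\}$.

Let $P$ be the minimal polynomial of $\alpha$ over $F$, and let $P^s$ be its image under an embedding $s$ of $F$. Every conjugate of $\alpha$ over $\mathbb Q$ is a root of exactly one $P^s$, and the roots of each $P^s$ are permuted by $\gamma\mapsto1/\gamma$. Both $\alpha$ and $1/\alpha$ are roots of $P$ itself. The remaining conjugates satisfy
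$$\sum_{\gamma\ne\alpha,1/\alpha}\big|\log|\gamma|\big|=2\omega .\tag{2.2}$$
Let $p_j$ be the sum of the $j$th powers of the roots of $P$. It is an algebraic integer in $F$.

Let $\mathcal O$ be the orbit in the definition of admissibility, and let $k$ be the least $j\ge1$ with $s_0(p_j)\ne\bar s_0(p_j)$. The orbit contains a pair $(\mathrm{id},s_1)$ with $s_1\ne\mathrm{id}$, and
$$p_j=s_1(p_j),\qquad 1\le j<k.\tag{2.3}$$
This gives $\alpha^j\le de^{j\omega}$ for $j<k$. Hence $k$ is finite, and $k\le C\log(2d)$.

Next we bound the conjugates of $p_k$. For a root $\gamma$ of $P^s$, put $z_\gamma=\gamma$ if $|\gamma|\le1$ and $z_\gamma=1/\bar\gamma$ otherwise. With $r=e^{-1/d}$ we have
$$\frac{|\gamma-\gamma'|}{\max\{1,|\gamma|\}\max\{1,|\gamma'|\}}\le|1-z_\gamma\bar z_{\gamma'}|\le r^{-1}|1-rz_\gamma\bar z_{\gamma'}| .$$
Summation over all pairs of roots of $P^s$ gives
$$\sum_{\gamma,\gamma'}\log|1-rz_\gamma\bar z_{\gamma'}|=-\sum_{j\ge1}\frac{r^j}{j}\Big|\sum_\gamma z_\gamma^j\Big|^2,$$
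and each diagonal term on the left is at least $-\log(2d)$. The product of the discriminants of the $P^s$ is a nonzero integer. Therefore
$$\sum_s\sum_{j\ge1}\frac{r^j}{j}\Big|\sum_{P^s(\gamma)=0}z_\gamma^j\Big|^2\le2d\log M(\alpha)+d+d\log(2d).$$
For $j\le k$ we have $r^j\ge1/C$. Also, by (2.2), replacing $z_\gamma^j$ by $\gamma^j$ for all $\gamma\ne\alpha$ changes an inner sum by $O(j\omega)=O(1)$. Hence
$$\Big|\sum_{P^s(\gamma)=0,\ \gamma\ne\alpha}\gamma^j\Big|\le C\sqrt d\log(2d),\qquad 1\le j\le k .$$
By (2.3) with $j=k-1$, a bound of the same form holds for $\alpha^k$; this is trivial if $k=1$. So $|s(p_k)|\le C\sqrt d\log(2d)$ for every $s$.

If $s$ is not real, then (2.2) and the symmetry of the roots give
$$|s(p_k)-\bar s(p_k)|=\Big|\sum_{P^s(\gamma)=0}(\gamma^k-\bar\gamma^{-k})\Big|\le Ck\omega .$$
The product of $s(p_k)-s'(p_k)$ over $(s,s')\in\mathcal O$ is a nonzero rational integer. Suppose that $h$ of these pairs have $s'=\bar s$. There are at most $2h$ others, so
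$$1\le\big(C\omega\log(2d)\big)^h\big(C\sqrt d\log(2d)\big)^{2h}.$$
This proves the lemma. $\square$

*Proof of Theorem 2.1.* Put $g(x)=\log x+\sqrt{\log x}$ for $x\ge1$. Since $\mathcal E_1(y)\ge(2c)^{-2}$, it is enough to prove $\mathcal E_m(y)\ge\kappa g(m)$ for some $\kappa>0$.

Suppose that this fails for a sequence of values $\kappa\to0$. For each of them choose a counterexample $(c,y,m)$ with $m$ minimal. We may assume that $c\to c_\infty\in I$. All limits below refer to this sequence, all assertions are meant for small $\kappa$, and the constants $C$ depend only on $I$ and $\tau$. We have $\kappa g(m)\ge1/C$. Thus $m\to\infty$, and quantities exponentially small in $m$ are negligible compared with $\kappa/m^2$.

Let $\mathbf a_j\in\mathbb Z^2$ be nearest to $yc^j\mathbf u$, and put $\boldsymbol\varepsilon_j=yc^j\mathbf u-\mathbf a_j$. By the minimality of $m$,
$$\sum_{k\le j<m}|\boldsymbol\varepsilon_j|^2\le\kappa\big(g(m)-g(k)\big)\le\kappa g(m/k),\qquad1\le k<m.\tag{2.4}$$

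*Step 1: A linear recurrence.* This step follows the determinant method of Kronecker and Pisot. Let $\delta>0$ be a small constant, and let $n_0$ be the least positive integer with $\sum_{n_0\le j<m}|\boldsymbol\varepsilon_j|^2\le\delta^2$. By (2.4), $m/n_0\to\infty$.

For $n_0<k\le m/4$, consider the integer $4k\times k$ matrix whose column $l$, for $0\le l<k$, lists the vectors $\mathbf a_{j+l}$ with $n_0\le j<n_0+2k$. Its first column has norm at most $Cc^{3k}$. Since
$$\mathbf a_{j+1}-c\mathbf a_j=c\boldsymbol\varepsilon_j-\boldsymbol\varepsilon_{j+1},$$
each later column differs from $c$ times its predecessor by a vector of norm at most $(1+c)\delta$. So every $k\times k$ minor has modulus at most $Cc^{3k}((1+c)\delta)^{k-1}$. Fix $\delta$ so that this is less than $1$ for all $k\ge2$ and $c\in I$. Then the minors vanish, and there is a nonzero $P_k\in\mathbb Z[z]$ of degree less than $k$ with
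$$P_k(S)\mathbf a_j=0,\qquad n_0\le j<n_0+2k.$$

Put $P=P_{n_0+1}$ and $\mathbf b=P(S)\mathbf a$. We claim that $\mathbf b_{n_0+k}=0$ for $0\le k\le m/4$. If $k$ were the first exception, then $k>n_0$, and
$$P_k(S)\mathbf b_j=P(S)P_k(S)\mathbf a_j=0,\qquad n_0\le j\le n_0+k.$$
At $j=n_0+k-\deg P_k$ this gives $\mathbf b_{n_0+k}=0$, proving the claim.

Remove from $P$ any power of $z$ dividing it. We find that $\mathbf a_j$ agrees for $2n_0\le j\le m/4$ with a two-sided linear recurrence sequence $\tilde{\mathbf a}_j=(\tilde a_j^{(1)},\tilde a_j^{(2)})\in\mathbb Q^2$. Let $Q\in\mathbb Z[z]$ be its minimal polynomial, taken primitive and with positive leading coefficient. Then $Q(0)\ne0$, and $d=\deg Q$ satisfies $1\le d\le n_0$.

Let $n$ be the least integer such that $n\ge d$ and $\tilde{\mathbf a}_j=\mathbf a_j$ for $n\le j\le m/4$. Put
$$R=\frac mn,\qquad\eta=\frac{\log R}{R},\qquad D=\lfloor m/20\rfloor .$$
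Since $n\le2n_0$, we have $R\to\infty$.

*Step 2: The roots of $Q$.* The polynomials $QG$, with $G\in\mathbb Z[z]$ and $\deg G<D-d$, form a sublattice $\Lambda$ of $\mathbb Z^D$. It is primitive by Gauss's lemma. Hence it has the same covolume as the lattice $\Lambda^\perp$ of integer vectors orthogonal to it, which has rank $d$.

The vectors
$$\big(\tilde a^{(s)}_{n+i+l}\big)_{0\le l<D},\qquad s=1,2,\quad 0\le i<d,$$
belong to $\Lambda^\perp$. Some $d$ of them are independent, since otherwise a nonzero polynomial of degree less than $d$ would annihilate $\tilde{\mathbf a}$. By (2.4), each is the sum of a vector of norm at most $R$ and a multiple of $(c^l)_{0\le l<D}$ of norm at most $Cc^{2n+D}$. Expanding their exterior product, we find that the covolume is at most $Cd\,c^{2n+D}R^d$.

By orthogonalization, the covolume of $\Lambda$ is also the product over $0\le l<D-d$ of
$$\min\{\|QG\|_2: G\in\mathbb R[z]\text{ monic of degree }l\}.$$
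These minima do not increase with $l$. So there is $W=QG$ of degree $D-1$, with $G$ real and monic, such that
$$M(Q)\le\|W\|_2\le\big(Cd\,c^{2n+D}R^d\big)^{1/(D-d)}=c\,(1+O(\eta)).\tag{2.5}$$

At $j_0=\lfloor m/4\rfloor-d$ we have $yc^{j_0}Q(c)\mathbf u=Q(S)\boldsymbol\varepsilon_{j_0}$. Since $\|Q\|_1\le C2^d$, this gives $|Q(c)|\le c^{-m/4+o(m)}$. A root $\alpha$ of $Q$ nearest to $c$ therefore satisfies $|c-\alpha|\le c^{-R/5}$, and (2.5) yields
$$M(Q)/|\alpha|\le1+O(\eta).\tag{2.6}$$
It follows that $Q$ is monic, that $\alpha$ is simple and real, and that all other roots have modulus at most $1+O(\eta)$. Put $Q_1=Q/(z-\alpha)$. Then $|Q_1(c)|$ and $|Q_1(\alpha)|$ are at least $C^{-d}$. In particular,
$$|c-\alpha|\le c^{-m/4+o(m)}.\tag{2.7}$$

Let $\mathbf A=(A_1,A_2)\in\mathbb Q(\alpha)^2$ be the coefficient of $\alpha^j$ in $\tilde{\mathbf a}_j$, so that $Q_1(S)\tilde{\mathbf a}_j=Q_1(\alpha)\alpha^j\mathbf A$. By (2.7), we have $|\tilde{\mathbf a}_j-y\alpha^j\mathbf u|\le e^{o(m)}$ for $n\le j\le m/4$. Applying $Q_1(S)$ to this difference at $j_0$, we obtain
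$$|\mathbf A-y\mathbf u|\le c^{-m/4+o(m)}.\tag{2.8}$$

*Step 3: The number $\tau$ belongs to $\mathbb Q(\alpha)$.* Consider
$$f(X)=\det\big(\tilde a^{(2)}_{n+i+l}-X\tilde a^{(1)}_{n+i+l}\big)_{0\le i,l<d}\in\mathbb Z[X].$$
A proper divisor of $Q$ in $\mathbb C[z]$ annihilates $\tilde a^{(2)}-X\tilde a^{(1)}$ for at most one $X$. Thus this sequence has minimal polynomial $Q$ for all but finitely many $X$, and $f\ne0$. For $X=A_2/A_1$ the sequence is annihilated by $Q_1$, so $f(A_2/A_1)=0$.

The expansion used in Step 2 gives $|f(X)|\le Cd\,c^{3n}(2R)^d=e^{o(m)}$ on $|X|=1$. The coefficients of $f$ obey the same bound. By (2.8) and Lemma 2.2, $A_2/A_1=\tau$. Hence $\tau\in\mathbb Q(\alpha)$ and $\mathbf A=A_1\mathbf u$. Also $d\ge3$, because $\mathbb Q(\tau)$ has both real and nonreal embeddings.

Under assumption (ii), Lemma 2.2 and (2.7) give $\alpha=c$, which is a contradiction. From now on assume (i).

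*Step 4: An upper bound for $R$.* Since $c_\infty$ is not a P.V. number, Lemma 2.3 and (2.6) show that $Q^*=\pm Q$. In particular $Q(0)=\pm1$, so $\tilde{\mathbf a}_j\in\mathbb Z^2$ for all $j\in\mathbb Z$. The root $1/\alpha$ is conjugate to $\alpha$, for otherwise $M(Q)\ge M(\alpha)^2\ge\alpha^2$. Let $\sigma$ be the automorphism of $\mathbb Q(\alpha)$ with $\sigma(\alpha)=1/\alpha$.

We claim that $\sigma(\tau)=\tau$. Suppose that this fails along a subsequence, and let $\beta$ be the norm of $\alpha$ from $\mathbb Q(\alpha)$ to $\mathbb Q(\tau)$. By (2.6),
$$|\beta|=\alpha e^{O(\eta)},\qquad|\sigma(\beta)|=\alpha^{-1}e^{O(\eta)},$$
and the images of $\beta$ under the remaining embeddings of $\mathbb Q(\tau)$ have modulus $e^{O(\eta)}$. Only finitely many algebraic integers of $\mathbb Q(\tau)$ satisfy such bounds, so we may assume that $\beta$ is constant. Then $|\beta|=c_\infty$, $|\sigma(\beta)|=1/c_\infty$, and the remaining images, of which there is at least one, have modulus $1$. Thus $c_\infty$ is a Salem number generating $\mathbb Q(\tau)$, contrary to (i). The claim follows.

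Lemma 2.4 now applies. Together with (2.6) it gives $R/\log R\le Cn\log^3(2n)$, and hence
$$n\ge\frac{R}{C\log^4R}.\tag{2.9}$$

*Step 5: The sequences $\mathbf a$ and $\tilde{\mathbf a}$ differ at $n-1$.* Write $Q=(z-\alpha)(z-1/\alpha)Q_0$. Then $Q_0^*=\pm Q_0$, and the roots of $Q_0$ have modulus $e^{O(\eta)}$. The coefficient of $\alpha^{-j}$ in $\tilde{\mathbf a}_j$ is $\sigma(\mathbf A)=\sigma(A_1)\mathbf u$. So, for some real $x$,
$$\tilde{\mathbf a}_j=A_1\alpha^j\mathbf u+x\alpha^{n-j}\mathbf u+\mathbf w_j,\qquad Q_0(S)\mathbf w=0 .$$
By (2.7) and (2.8),
$$x\alpha^{n-j}\mathbf u=(\tilde{\mathbf a}_j-\mathbf a_j)-\boldsymbol\varepsilon_j-\mathbf w_j+O(c^{-m/9}),\qquad0\le j\le m/8 .\tag{2.10}$$
Applying $Q_0(S)$ at $j=n$ shows that $|x|\le C^d$. Thus (2.4) and (2.10) give
$$\sum_{j=D}^{D+2d}|\mathbf w_j|^2\le C\kappa .\tag{2.11}$$

For any scalar sequence $b_j=B_1\alpha^j+B_2\alpha^{-j}+h_j$ with $Q_0(S)h=0$, we have
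$$\det(b_{j+i+l})_{0\le i,l<d}=B_1B_2(\alpha-\alpha^{-1})^2Q_0(\alpha)^2Q_0(\alpha^{-1})^2\det(h_{j+i+l})_{0\le i,l<d-2}.$$
For distinct roots this is the Vandermonde factorization of a Hankel matrix, and the general case follows by continuity. The modulus of the left side does not depend on $j$, because $|Q(0)|=1$.

Choose $X$ with $|X|=1$ and $|f(X)|\ge1$, and take $b=\tilde a^{(2)}-X\tilde a^{(1)}$ and $j=D$. If $n=d$, then $|B_1B_2|\le C^d$, and Hadamard's inequality with (2.11) gives
$$1\le C^d(C\kappa)^{(d-2)/2}.$$
This is impossible for small $\kappa$, since $d\ge3$. Therefore $n>d$. By the definition of $n$, this means that $\tilde{\mathbf a}_{n-1}\ne\mathbf a_{n-1}$.

*Step 6: The sequence $\mathbf w$ is small near $n$.* The polynomial
$$\widetilde W(z)=\frac{z-1/\alpha}{z-\alpha}\,W(z)$$
is monic, has degree $D-1$, and is divisible by $Q_0$. On the unit circle $|\widetilde W|=|W|/\alpha$. So, by (2.5), the squares of its nonleading coefficients have sum $O(\eta)$.

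Put $\mathbf v_j=\mathbf w_{j+1}-\mathbf w_j/\alpha$. Since $Q_0^*=\pm Q_0$, we have $\widetilde W(S^{-1})\mathbf v=0$. The Cauchy–Schwarz inequality yields
$$|\mathbf v_j|^2\le C\eta\sum_{i=1}^{D-1}|\mathbf v_{j+i}|^2,\qquad j\in\mathbb Z .$$
Let $V_j=\sum_{i=j}^{2D}|\mathbf v_i|^2$. For $j\le D$ we get $|\mathbf v_j|^2\le C\eta V_{j+1}$, and hence $V_j\le(1+C\eta)V_{j+1}$. For $n\le j\le2D$, relation (2.10) gives
$$\mathbf v_j=\boldsymbol\varepsilon_j/\alpha-\boldsymbol\varepsilon_{j+1}+O(c^{-m/9}),$$
so $V_n\le C\kappa\log R$ by (2.4). Consequently
$$|\mathbf v_j|^2\le C\kappa\eta(\log R)\,e^{C\eta\max\{n-j,0\}},\qquad j\le D .$$

Now $\mathbf w_j=\sum_{i\ge0}\alpha^{-i}\mathbf v_{j-1-i}$, because the roots of $Q_0$ have modulus greater than $1/\alpha$. Put $L=\lfloor R/\log^5R\rfloor$. Then $\eta L\to0$, and $L=o(n)$ by (2.9). We conclude that
$$\sum_{|j-n|\le2L}|\mathbf w_j|^2\le CL\kappa\eta\log R\le\frac{C\kappa}{\log^3R}.\tag{2.12}$$

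*Step 7: A shorter counterexample.* At $j=n$, relations (2.10) and (2.12) give $|x|\le1$. At $j=n-1$ they give $|x|\ge1/C$, since $\tilde{\mathbf a}_{n-1}-\mathbf a_{n-1}$ is a nonzero integer vector and the coordinates of $\boldsymbol\varepsilon_{n-1}$ have modulus at most $1/2$. Hence there is an integer $i_0$ with $|i_0|\le C$ such that $y'=xc^{i_0}$ satisfies $1/(2c)\le|y'|\le1/2$.

By (2.7) and (2.10),
$$\langle xc^i\rangle\le|\boldsymbol\varepsilon_{n-i}|+|\mathbf w_{n-i}|+O(c^{-m/9}),\qquad|i|\le2L .$$
Here $n-2L\ge n/2$. Put $\Gamma=g(m)-g(n/2)$, which is $O(\log R)$. Since $L<m$, the minimality of $m$, together with (2.4) and (2.12), gives
$$\sqrt{\kappa g(L)}\le\sqrt{\mathcal E_L(y')}\le\sqrt{\kappa\Gamma}+C\sqrt\kappa\,(\log R)^{-3/2}.$$
Thus $g(L)\le\Gamma+o(1)$.

Let $\ell=\log(2R)$ and $\ell'=\log(n/2)$. By (2.9) we have $\ell'\ge\ell/2$, so
$$\Gamma=\ell+\sqrt{\ell+\ell'}-\sqrt{\ell'}\le\ell+\tfrac35\sqrt\ell .$$
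On the other hand, $g(L)=\ell+\sqrt\ell-O(\log\ell)$. As $\ell\to\infty$, this is a contradiction. $\square$

**Example 2.5.** (a) Every real cubic irrational with nonreal conjugates, such as $\sqrt[3]2$, is admissible. Indeed, the orbit has at most six pairs and contains $(s_0,\bar s_0)$ and $(\bar s_0,s_0)$. Salem numbers have even degree, so here condition (i) says only that $I$ contains no P.V. number.

(b) The number $\sqrt[4]2$ is admissible. The orbit corresponds to the four pairs $(\gamma,-\gamma)$ with $\gamma^4=2$, and two of these are complex conjugate pairs.

(c) Every Salem number is admissible. The orbit corresponds to the pairs $(\gamma,1/\gamma)$ of its conjugates, and all but two of these are complex conjugate pairs.

## 3. Absolute continuity and the exceptional values of $c$

The admissible number $\tau$ remains fixed. Let $\{N_t\}$, $\{Y'_t\}$ and $\{Y''_t\}$ be independent Poisson processes with parameters $a$, $b/2$ and $b/2$. Put $Y_t=Y'_t+\tau Y''_t$ and $q=b/(a+b)$. The number of jumps of $\{Y_t\}$ before the first jump of $\{N_t\}$ is geometric. Hence (1.2) holds with $\rho=\rho_q$, where
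$$\widehat\rho_q(z)=\frac{1-q}{1-q(e^{iz}+e^{i\tau z})/2}.\tag{3.1}$$
Write $\mu_{c,q}$ for the law (1.1).

The law $\rho_q$ is compound Poisson with Lévy measure
$$\sum_{k\ge1}\frac{q^k}{k}\Big(\frac{\delta_1+\delta_\tau}{2}\Big)^{k*},$$
which increases with $q$. So $\mu_{c,q}$ is infinitely divisible, and it is a convolution factor of $\mu_{c,q'}$ whenever $q<q'$. Its convolution powers are denoted by $\mu_{c,q}^{t*}$.

**Theorem 3.1.** *Let $c>1$.*

(a) *If $c$ is a P.V. number and $\tau\in\mathbb Q(c)$, then $\mu_{c,q}^{t*}$ is continuous-singular for all $q\in(0,1)$ and $t>0$.*

(b) *Suppose that $c$ is not as in* (a) *and is not a Salem number generating $\mathbb Q(\tau)$. Then there are $0<q_1\le q_2<1$ such that $\mu_{c,q}$ is continuous-singular for $q<q_1$, is absolutely continuous for $q>q_1$, and has a bounded continuous density for $q>q_2$.*

(c) *For $c$ as in* (b) *and any $q\in(0,1)$, there are $0<t_1\le t_2<\infty$ such that $\mu_{c,q}^{t*}$ is continuous-singular for $t<t_1$, is absolutely continuous for $t>t_1$, and has a bounded continuous density for $t>t_2$.*

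For $\tau$ as in Example 2.5(a), parts (a) and (b) cover every real $c>1$. In the next theorem the noise is fixed and need not be infinitely divisible.

**Theorem 3.2.** *Let $U_0,U_1,\dots$ be independent with a common law $\rho$ that has a finite logarithmic moment and has atoms at $0$, $1$ and $\tau$. Then there is $c_0>1$ such that $\sum_{j\ge0}c^{-j}U_j$ has a bounded continuous density for every $c\in(1,c_0)$. In particular, this applies to $\mu_{c,q}$ for each fixed $q$.*

Theorem 2.1 gives only logarithmic decay of the characteristic function. The following lemma turns this into integrability. It refines the counting argument of Erdős [7] and Kahane [8] by applying Theorem 2.1 to the difference of two frequencies. For algebraic $c$, related encodings of frequencies appear in [4, 5].

**Lemma 3.3.** *Let $I$ be as in Theorem 2.1. Then there is $t_0>0$ such that, for every $c\in I$,*
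$$\int_{-\infty}^\infty\exp\Big(-t_0\sum_{j=0}^\infty\langle c^{-j}z\rangle^2\Big)dz<\infty .$$

*Proof.* Let $\kappa$ be given by Theorem 2.1. We first show that, for a sufficiently large $t$ depending only on $\kappa$ and $\max I$,
$$c^m\int_0^{1/2}e^{-t\mathcal E_m(y)}\,dy\le2,\qquad m\ge1.\tag{3.2}$$

To each $y\in[0,1/2]$ attach integers $m=T_0>T_1>\dots>T_r\ge0$ as follows. Given $T_i$, let $T_{i+1}$ be the largest integer $s\in[0,T_i)$ with
$$\sum_{s\le j<T_i}\langle yc^j\rangle^2\ge\frac\kappa4\log(T_i-s+1).$$
If there is none, stop, and put $r=i$ and $T_{r+1}=-1$.

Let $\Omega$ be the set of $y$ with a given sequence $(T_i)$, and let $y,y'\in\Omega$. If $T_{i+1}<s<T_i$, then the inequality $\langle x-x'\rangle^2\le2\langle x\rangle^2+2\langle x'\rangle^2$ gives
$$\mathcal E_{T_i-s}\big((y-y')c^s\big)<\kappa\log(T_i-s+1).$$
By Theorem 2.1, $|y-y'|$ does not lie in $[\frac12c^{-s-1},\frac12c^{-s}]$. Therefore, for $0\le i\le r$,
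$$|y-y'|\le\tfrac12c^{-T_{i+1}-1}\quad\text{implies}\quad|y-y'|\le\tfrac12c^{-T_i}.$$

The case $i=r$ shows that $\Omega$ lies in one interval of length $\frac12c^{-T_r}$. For $i<r$, the part of $\Omega$ in an interval of length $\frac12c^{-T_{i+1}}$ is covered by $\lceil c\rceil$ intervals of length $\frac12c^{-T_i}$. So $\Omega$ has Lebesgue measure at most $\lceil c\rceil^rc^{-m}$.

On $\Omega$ we have $\mathcal E_m\ge\frac\kappa4\sum_{i=1}^r\log(l_i+1)$, where $l_i=T_{i-1}-T_i$. Summing over all possible sequences, we bound the left side of (3.2) by
$$\sum_{r=0}^\infty\Big(\lceil c\rceil\sum_{l=1}^\infty(l+1)^{-t\kappa/4}\Big)^r .$$
This is at most $2$ for large $t$, proving (3.2). We may also assume $t\kappa>1$.

Take $t_0=2t$. On $[\frac12c^{m-2},\frac12c^{m-1}]$ substitute $z=yc^{m-1}$. Then $1/(2c)\le y\le1/2$, and the sum in the exponent is at least $\mathcal E_m(y)$. By Theorem 2.1 and (3.2), this interval contributes at most $2(m+1)^{-t\kappa}$ to the integral. These contributions are summable over $m\ge1$, and the integrand is even and bounded. $\square$

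*Proof of Theorem 3.1.* (a) Choose a positive integer $h$ with $h\tau\in\mathbb Z[c]$. For $j\ge0$ the traces of $hc^j$ and $h\tau c^j$ are integers. Since $c$ is a P.V. number, $\langle hc^j\rangle$ decays exponentially as $j\to\infty$, and it clearly does so as $j\to-\infty$. By (3.1), there is a constant $C=C(q)$ with $|\widehat\rho_q(2\pi x)|\ge e^{-C\langle x\rangle}$. Hence, as in Erdős [6],
$$|\widehat\mu_{c,q}(2\pi hc^k)|^t\ge\exp\Big(-Ct\sum_{j\in\mathbb Z}\langle hc^j\rangle\Big)>0$$
for all $k$. The Riemann–Lebesgue lemma excludes absolute continuity, and Wolfe's theorem gives the assertion.

(b) and (c) Since $1-\cos2\pi x\ge8\|x\|^2$, formula (3.1) yields
$$|\widehat\rho_q(2\pi x)|\le\Big(1+\frac{4q}{1-q}\langle x\rangle^2\Big)^{-1}\le\exp\Big(-2\langle x\rangle^2\log\frac{1+q}{1-q}\Big).$$
The second inequality uses $2\langle x\rangle^2\le1$ and the concavity of the logarithm. The set $I=\{c\}$ satisfies (i) or (ii) of Theorem 2.1. By (1.2) and Lemma 3.3, the function $|\widehat\mu_{c,q}|^t$ is integrable whenever
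$$2t\log\frac{1+q}{1-q}\ge t_0 .$$
In that case $\mu_{c,q}^{t*}$ has a bounded continuous density.

For the opposite direction we use Theorem 2.2 of Watanabe [22]: if (1.2) holds with a discrete $\rho$, then $\mu$ has Hausdorff dimension at most $H(\rho)/\log c$, where $H$ denotes entropy. Now $\rho_q^{t*}$ is the law of a sum of $K$ terms, each equal to $1$ or $\tau$, where $EK=tq/(1-q)$. Thus
$$H(\rho_q^{t*})\le H(K)+EK\log2 .$$
The right side tends to $0$ with $EK$, since the geometric law has the largest entropy among laws on the nonnegative integers with a given mean. So $\mu_{c,q}^{t*}$ is continuous-singular when $tq/(1-q)$ is small.

Finally, absolute continuity passes from a convolution factor to the whole law, and the law is of pure type. The existence of the thresholds follows. $\square$

*Proof of Theorem 3.2.* We have
$$1-|\widehat\rho(z)|^2=\iint\big(1-\cos z(x-x')\big)\rho(dx)\rho(dx').$$
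The three atoms therefore give $|\widehat\rho(2\pi x)|\le e^{-\gamma\langle x\rangle^2}$ for some $\gamma>0$.

No P.V. number is smaller than $1.32$ (Siegel [18]), and only finitely many Salem numbers of a given degree are smaller than $1.32$. So some interval $I=[c_1,c_2]$ with $1<c_1<c_2$ satisfies (i). Let $t_0$ be given by Lemma 3.3. For every $c$ close enough to $1$ there is an integer $k\ge t_0/\gamma$ with $c^k\in I$. Split the product (1.2) into residue classes modulo $k$. Hölder's inequality gives
$$\int|\widehat\mu(2\pi z)|\,dz\le\prod_{i=0}^{k-1}\bigg(\int\exp\Big(-k\gamma\sum_{j=0}^\infty\langle c^{-kj}c^{-i}z\rangle^2\Big)dz\bigg)^{1/k}.$$
Each factor is finite by Lemma 3.3, applied to $c^k$. Thus $\widehat\mu$ is integrable. $\square$

**Example 3.4.** Let $\tau=\sqrt[3]2$.

(a) Give the maps $\lambda x$, $\lambda x+1$, $\lambda x+\tau$ any positive weights. There is $\lambda_0<1$ such that the self-similar measure has a continuous density for every $\lambda\in(\lambda_0,1)$.

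(b) Let $X_\lambda$ and $X'_\lambda$ be independent, each distributed as the Bernoulli convolution with ratio $\lambda$. Then $X_\lambda+\tau X'_\lambda$ has a continuous density for all $\lambda$ close enough to $1$.

(c) The number $c=1+\sqrt[3]2+\sqrt[3]4$ is a P.V. number generating $\mathbb Q(\tau)$, so $\mu_{c,q}$ is continuous-singular for all $q$. If $c$ is any transcendental number greater than $1$, or any Salem number, then $\mu_{c,q}$ has a bounded continuous density for all $q$ close enough to $1$.
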